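\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\gH}{\mathfrak{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bU}{\mathbb{U}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\ga}{\mathfrak{a}}
\newcommand{\gm}{\mathfrak{m}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\st}{\mathsf{t}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
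\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\tPsi}{\widetilde\Psi}

\title[Fluctuations with arbitrary repulsive cores]{Fluctuations of Bose gases with arbitrary repulsive cores, uniformly in time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $N$ bosons in $\R^3$ interacting through a mean-field potential plus an arbitrary radial repulsion of bounded range and scattering length $O(1/N)$. We prove that the wave function is approximated in norm by a condensate and a renormalized Bogoliubov dynamics. This covers all scalings from mean-field to Gross--Pitaevskii, hard spheres included, and it holds uniformly for all times when the condensate disperses. We also find exactly when the renormalization can be omitted. For the mean-field potential $|x|^{-s}$ this is the case if and only if $s<5/2$, and up to a phase if and only if $s<8/3$.
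\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Let $\gH=L^2(\R^3)$. We study the evolution $\Psi_N(t)=e^{-itH_N}\Psi_N(0)$ in $\gH^N=\bigotimes_{\rm sym}^N\gH$ generated by
\begin{equation}\label{eq:H}
H_N=\sum_{j=1}^N-\Delta_{x_j}+\sum_{j<k}\Big(v_N+\frac{w}{N-1}\Big)(x_j-x_k).
\end{equation}
The potential $w$ is real and even, and
\begin{equation}\label{eq:w}
w^2\le C(1-\Delta).
\end{equation}
The potential $v_N:\R^3\to[0,\infty]$ is measurable, radial, and zero outside a ball independent of $N$. We define $H_N$ by its quadratic form. If there is a hard core, the form domain is not dense, and we set $e^{-itH_N}=0$ on its orthogonal complement.

The zero-energy scattering solution $f_N$ satisfies $-2\Delta f_N+v_Nf_N=0$ and $f_N\to1$ at infinity. For unbounded $v_N$ it is the decreasing limit of the solutions for $\min(v_N,m)$. Outside the range of $v_N$ we have $f_N=1-\ga_N/|x|$, where $\ga_N$ is the scattering length \cite[App.~C]{LSSY}. The positive measure
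\[
g_N:=2(N-1)\Delta f_N
\]
has mass $8\pi(N-1)\ga_N$, and it equals $(N-1)v_Nf_N$ if $v_N$ is integrable. Our only further assumption on $v_N$ is
\begin{equation}\label{eq:v}
\sup_NN\ga_N<\infty,\qquad g_N\rightharpoonup g\quad\text{weakly as measures}.
\end{equation}
The second condition follows from the first along a subsequence, and $N$ may run through any infinite set of integers. Examples are $v_N=v/(N-1)$ and $v_N=N^{3\beta-1}v(N^\beta x)$ with $v\in L^1$, and hard spheres of radius $\ga/N$.

The condensate solves the Hartree equation with potential $W_N=w+g_N$:
\begin{equation}\label{eq:Hartree}
i\dot u_N=h_Nu_N,\qquad h_N=-\Delta+W_N*|u_N|^2-\tfrac12\ip{|u_N|^2,W_N*|u_N|^2},
\end{equation}
with $u_N(0)=u_0$. We write $u$ and $h$ for the corresponding objects with $W=w+g$. For a unit vector $\varphi$, every $\Psi\in\gH^N$ has a unique expansion
\begin{equation}\label{eq:expansion}
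\Psi=\sum_{k=0}^N\binom Nk^{-1/2}\sum_{|I|=k}\psi_k(x_I)\prod_{j\notin I}\varphi(x_j),\qquad \psi_k\in\bigotimes\nolimits^k_{\rm sym}\{\varphi\}^\perp .
\end{equation}
The map $U_N[\varphi]\Psi=\bigoplus_k\psi_k$, introduced in \cite{LNSS}, is an isometry into the Fock space $\cF$ over $\gH$. Our aim is to prove that
\begin{equation}\label{eq:aim}
\boxed{\lim_{N\to\infty}\ \sup_t\ \big\|U_N[u_N(t)]\Psi_N(t)-\Phi(t)\big\|=0,}
\end{equation}
where $\Phi(t)$ follows a renormalized Bogoliubov dynamics. The supremum is over bounded intervals in general, and over $[0,\infty)$ when $u$ disperses.

For $v_N=0$ and fixed $t$, this is the theorem of Lewin, Nam and Schlein \cite{LNS}, which followed work on coherent states \cite{Hepp,GV,GMM}. Condition \eqref{eq:w} allows $|x|^{-s}$ for $s\le1$. More singular fixed potentials were treated at the level of density matrices in \cite{KP}. Norm approximations for $N^{3\beta-1}v(N^\beta x)$ with $\beta<1$ were obtained in \cite{GM,NN,BCS,BNNS}, among others. Caraci, Oldenburg and Schlein \cite{COS} reached the Gross--Pitaevskii case $\beta=1$ for $v\in L^3$ and $u_0\in H^6$, with an error $N^{-1/8}$ times a double exponential in $t$. Nam, Rademacher and Soffer \cite{NRS} proved a bound of order $N^{-1/2}$ uniformly in time, in the mean-field scaling and for nonnegative decreasing $v\in C_c^2$. See \cite{BBM} for a linearly growing error on the torus. The derivations of the Gross--Pitaevskii equation in \cite{ESY,Pickl,BdOS,BS} need integrable potentials, and their bounds are not uniform in time. We know of no earlier dynamical result for hard spheres in this regime, and of none that is uniform in time.

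We do not propagate bounds on the number of excitations. Instead we construct approximate solutions by multiplying states with finitely many excitations by a Jastrow factor \cite{Jastrow}. Trial states of this type were used for the energy of hard spheres in \cite{BBCOS}. About the true solution we use only the bound $\|H_N\Psi_N\|\le CN$, as in \cite{ESY}, which we exploit through a pointwise domination of resolvents. The potential $g_N$ in \eqref{eq:Hartree} goes back to \cite{BdOS}.

Section \ref{sec:main} contains the statements. In Section \ref{sec:comp} we compare $u_N$ with $u$. Section \ref{sec:dyn} derives and solves the effective equation, and Section \ref{sec:conv} proves the main theorem. The facts we need about \eqref{eq:Hartree} are collected in the appendix.

\section{Main result}\label{sec:main}

\noindent{\bf Notation.} We set $n=N-1$ and $Y(x)=(8\pi|x|)^{-1}$, and $\zeta_\eps\ge0$ is a smooth radial mollifier supported in $\{|x|\le\eps\}$. The Fock space over $\{u(t)\}^\perp$ is $\cF_+(t)$, the number operator is $\cN$, the vacuum is $\Omega$, and $\se(\xi)=e^{a^\dagger(\xi)}\Omega$. The propagators of $h_N$ and $h$ are $S_N(t)$ and $S(t)$, and $\Gamma(S)=\bigoplus_kS^{\otimes k}$. Constants $C$ never depend on $N$ or $t$.

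\smallskip
Let $g_\eps=g*\zeta_\eps$, and let $u_\eps,h_\eps$ correspond to $W_\eps=w+g_\eps$. Let $\bU_\eps(t)$ be the propagator of the Bogoliubov Hamiltonian
\[
{\rm d}\Gamma(h_\eps+K_1)+\frac12\iint\big(K_2(x,y)a^\dagger(x)a^\dagger(y)+{\rm h.c.}\big),
\]
where $K_1$ and $K_2$ are $u_\eps(x)W_\eps(x-y)\overline{u_\eps(y)}$ and $u_\eps(x)W_\eps(x-y)u_\eps(y)$, projected orthogonally to $u_\eps$. We will use \cite[Theorem 1]{LNS} in the following form. For the pair interaction $W_\eps/n$, if $U_N[u_0]\Psi_N(0)\to\Phi_0$, then
\begin{equation}\label{eq:LNS}
U_N[u_\eps(t)]\Psi_N(t)\to\bU_\eps(t)\Phi_0\qquad\text{for every }t\ge0 .
\end{equation}
It is stated there for $\Phi_0$ of finite kinetic energy, and it extends by density.

\begin{theorem}[Fluctuations in the presence of a repulsive core]\label{thm:main}
Assume \eqref{eq:w} and \eqref{eq:v}, and let $u_0\in H^4(\R^3)$ be normalized. There are unitaries $\bU(t):\cF_+(0)\to\cF_+(t)$, depending only on $w$, $g$ and $u_0$, with the following properties.
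\begin{itemize}
\item[(i)] If $U_N[u_0]\Psi_N(0)\to\Phi_0$, then for every $T<\infty$
\begin{equation}\label{eq:main}
\lim_{N\to\infty}\ \sup_{0\le t\le T}\big\|U_N[u_N(t)]\Psi_N(t)-\bU(t)\Phi_0\big\|=0 .
\end{equation}
\item[(ii)] If also $w\in L^1\cap L^2$, $u_0\in W^{2,1}$ and $\int_0^\infty\|u(t)\|_\infty^2\,dt<\infty$, then \eqref{eq:main} holds with $T=\infty$.
\item[(iii)] $\bU(t)$ is the strong limit as $\eps\to0$ of $e^{-i\int_0^t\mathcal E_\eps}\,\bU_\eps(t)$, where
\[
\mathcal E_\eps=\tfrac12\big\langle|u_\eps|^2,\big(g_\eps\,(Y*g_\eps)\big)*|u_\eps|^2\big\rangle .
\]
\end{itemize}
\end{theorem}

From now on, $\cI=[0,T]$ and $\gm(t)=1$ in case (i), while $\cI=[0,\infty)$ and $\gm(t)=\ip t^{-3/2}$ in case (ii). The proof also shows that
\begin{equation}\label{eq:compact}
\{\Gamma(S(t))^*\bU(t)\Phi_0:\ t\in\cI\}\quad\text{is precompact.}
\end{equation}

The integrability condition in (ii) concerns only the limiting one-body equation. It holds for the defocusing cubic equation, by \cite{GV85} and the endpoint Strichartz estimate \cite{KT}. It also holds in the setting of \cite{NRS}, by \cite{GM}.

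\begin{corollary}[Gross--Pitaevskii regime]\label{cor:GP}
Let $w=0$ and $v_N=N^2v(Nx)$, where $v:\R^3\to[0,\infty]$ is radial and compactly supported, with scattering length $\ga$. Let $u_0\in H^4\cap W^{2,1}$ and $U_N[u_0]\Psi_N(0)\to\Phi_0$ with $\|\Phi_0\|=1$. Then $u$ solves the Gross--Pitaevskii equation with coupling $8\pi\ga$, and
\[
\lim_{N\to\infty}\sup_{t\ge0}\big\|U_N[u(t)]\Psi_N(t)-e^{4\pi i\ga\int_0^t\|u\|_4^4}\,\bU(t)\Phi_0\big\|=0 .
\]
In particular, the one-particle density matrix of $\Psi_N(t)$ converges in trace norm to $|u(t)\rangle\langle u(t)|$, uniformly in $t\ge0$.
\end{corollary}

\begin{proof}
Here $g=8\pi\ga\delta_0$. The measure $g_N$ is radial, has mass $8\pi\ga n/N$ and has range $O(1/N)$. With $\rho=|u|^2$ this gives
\[
N(g-g_N)*\rho=8\pi\ga\rho+O(N^{-1}\|\rho\|_{W^{2,\infty}}).
\]
The first claim now follows from Lemmas \ref{lem:comp} and \ref{lem:Hartree} below. By \eqref{eq:compact}, the fraction $\ip{\cN}/N$ of excited particles tends to zero uniformly in $t$, which gives the second claim.
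\end{proof}

We next return to a fixed potential in the mean-field scaling. Theorem \ref{thm:main} applies to every integrable radial core, and it allows us to decide when $u_N$ can be replaced by $u$.

\begin{theorem}[Range of validity of the uncorrected approximation]\label{thm:sharp}
Let $v\ge0$ be radial, integrable and compactly supported, and let $v_N=v/n$, so that $g=v$. Put $\delta_N=\int v(1-f_N)$. Assume \eqref{eq:w}, $u_0\in H^4$ and $U_N[u_0]\Psi_N(0)\to\Phi_0\ne0$.
\begin{itemize}
\item[(a)] $U_N[u(t)]\Psi_N(t)$ converges for every $t\ge0$ if and only if $v\in H^{-1}(\R^3)$. The limit is then $\lim_{\eps\to0}\bU_\eps(t)\Phi_0$.
\item[(b)] $\inf_{\theta\in\R}\|U_N[u(t)]\Psi_N(t)-e^{i\theta}\bU(t)\Phi_0\|\to0$ for every $t\ge0$ if and only if $\sqrt N\delta_N\to0$.
\end{itemize}
For $w+v=|x|^{-s}$ with $0<s<3$, these conditions read $s<5/2$ and $s<8/3$, respectively.
\end{theorem}

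\begin{remark}[Limitations]
We obtain no rate of convergence, whereas \cite{COS,NRS} give one for their potentials. We work in three dimensions with $u_0\in H^4$, whereas \cite{LNS} allows any dimension and $u_0\in H^1$ when $v_N=0$. Radial symmetry is required of $v_N$, but not of $w$.
\end{remark}

\section{Comparison with the uncorrected Hartree state}\label{sec:comp}

In this section $\rho=|u|^2$ and $Q=1-|u\rangle\langle u|$. The next lemma uses only \eqref{eq:main} and \eqref{eq:compact}.

\begin{lemma}[Change of the condensate]\label{lem:comp}
Put
\[
\lambda_N=\int_\cI\|(g-g_N)*\rho\|_\infty\,dt,\qquad\theta_N(t)=\frac N2\int_0^t\ip{\rho,(g-g_N)*\rho}.
\]
If $\sqrt N\lambda_N\to0$, then $U_N[u(t)]\Psi_N(t)-e^{i\theta_N(t)}\bU(t)\Phi_0\to0$ uniformly on $\cI$.
\end{lemma}

\begin{proof}
We have $i\partial_t(u_N-u)=h_N(u_N-u)+(h_N-h)u$, and by Lemma \ref{lem:Hartree}
\[
\|(h_N-h)u\|\le C\gm^2\|u_N-u\|+C\|(g-g_N)*\rho\|_\infty .
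\]
Hence $\|u_N-u\|\le C\lambda_N$. Let $\alpha_N=\ip{u,u_N}$ and $\rho'=|u_N|^2-\rho$. Then
\begin{equation}\label{eq:alpha}
i\dot\alpha_N=\tfrac12\ip{\rho,(g_N-g)*\rho}-\tfrac12\ip{\rho',W_N*\rho'}+\ip{(h_N-h)u,u_N-u},
\end{equation}
so that $\alpha_N=1+i\theta_N/N+O(\lambda_N^2)$.

For bounded $\xi\perp\varphi$ we have $U_N[\varphi](\varphi+\xi/\sqrt N)^{\otimes N}\to\se(\xi)$ uniformly. Put $z_N=\sqrt NQu_N$, so that $|\alpha_N|^2=1-\|z_N\|^2/N$. For bounded $\xi,\xi'\perp u$, computing the scalar product of two product states shows that $\ip{\se(\xi),U_N[u]U_N[u_N]^*\se(\xi')}$ equals
\begin{equation}\label{eq:overlap}
\alpha_N^N\Big(1+\frac{\alpha_N^{-1}\ip{\xi,z_N}-\ip{z_N,\xi'}+\ip{\xi,\xi'}+o(1)}N\Big)^N+o(1).
\end{equation}
If $\sqrt N\lambda_N\to0$, this is $e^{i\theta_N}\ip{\se(\xi),\se(\xi')}+o(1)$. By \eqref{eq:compact}, $\bU(t)\Phi_0$ is approximated, uniformly in $t$, by finite combinations of such vectors with bounded coefficients. Since $U_N[u]U_N[u_N]^*$ is a contraction, the claim follows from \eqref{eq:main}.
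\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
We have $\lambda_N\le C\delta_N$, so Lemma \ref{lem:comp} gives the ``if'' part of (b). Next, $n(1-f_N)=Y*(vf_N)$ and $f_N\to1$ away from the origin. Hence $N\delta_N\to\int v\,(Y*v)$, which is finite exactly when $v\in H^{-1}$.

Suppose $v\in H^{-1}$. Then $\theta_N\to\int_0^t\mathcal E$, where $\mathcal E=\frac12\ip{\rho,(v\,(Y*v))*\rho}$. Moreover $\mathcal E_\eps\to\mathcal E$, because $g_\eps\to v$ in $H^{-1}$, $Y*g_\eps\to Y*v$ in $H^1_{\rm loc}$ and $u_\eps\to u$ in $H^4$. Lemma \ref{lem:comp} and Theorem \ref{thm:main}(iii) give the ``if'' part of (a), with the stated limit.

Suppose $v\notin H^{-1}$. Then $N\delta_N\to\infty$, while $1-f_N\le C/(N|x|)$. So the probability measures $(g-g_N)/\delta_N$ converge to $\delta_0$. By Gronwall's lemma, $(u_N-u)/\delta_N$ converges in $C([0,T];L^2)$ to the solution $z$ of the linearized Hartree equation with $z(0)=0$ and source $-(\rho-\frac12\|u\|_4^4)u$. Thus
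\[
Q(t)z(t)=it\,Q(0)|u_0|^2u_0+o(t).
\]
This is nonzero for small $t>0$, since the continuous function $|u_0|$ is not constant on $\{u_0\ne0\}$.

Pass to a subsequence with $\sqrt N\delta_N\to c\in[0,\infty]$. If $c=\infty$, then \eqref{eq:overlap} tends to zero for small $t>0$. So $U_N[u]\Psi_N\rightharpoonup0$, and the convergence fails in both (a) and (b). If $c<\infty$, then \eqref{eq:overlap} gives
\[
U_N[u]\Psi_N=e^{iN\arg\alpha_N}\,e^{a^\dagger(cQz)-a(cQz)}\,\bU(t)\Phi_0+o(1).
\]
A nontrivial Weyl operator has no eigenvector, so the convergence in (b) fails if $c>0$. By \eqref{eq:alpha}, $\partial_t(N\arg\alpha_N)=\frac12N\delta_N(\|u\|_4^4+o(1))$ locally uniformly in $t$. By the Riemann--Lebesgue lemma, $e^{iN\arg\alpha_N}\rightharpoonup0$ in $L^2_{\rm loc}(dt)$. This unimodular factor therefore cannot converge for every $t$, and the convergence in (a) fails.

Finally, let $v=|x|^{-s}\one_{|x|\le1}$. It lies in $H^{-1}$ if and only if $s<5/2$. For $s\ge5/2$ put $r_N=N^{-1/(s-2)}$. From $n(1-f_N)=Y*(vf_N)$ we get $1-f_N\le\min(1,C(r_N/|x|)^{s-2})$. Hence $f_N\ge1/2$ for $|x|\ge Cr_N$, and the same identity gives a matching lower bound for $Cr_N\le|x|\le1/2$. Therefore $\delta_N\asymp N^{-1}\log N$ for $s=5/2$, and $\delta_N\asymp N^{-(3-s)/(s-2)}$ for $s>5/2$. This is $o(N^{-1/2})$ exactly when $s<8/3$.
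\end{proof}

\section{The correlated dynamics}\label{sec:dyn}

Until Section \ref{sec:proof} we assume that each $v_N$ is bounded. No estimate will depend on $\|v_N\|_\infty$. To lighten the notation we take the range of $v_N$ to be $1$, and we write $f=f_N$, $\omega=1-f$, $r=|x|$, $\rho=|u_N|^2$ and $K=\sum_j-\Delta_{x_j}$. Constants $C_0$ are independent of the parameter $\ell$ and of the test vector $\chi$ introduced below. Constants $C$ and the threshold for ``$N$ large'' may depend on them.

\subsection{Describing the correlations}

We have $f>0$, $f\in W^{2,\infty}$ and $n\omega=Y*g_N$. By Newton's theorem, $r^2f'(r)=g_N(\{|y|\le r\})/(8\pi n)$ is increasing, and
\begin{equation}\label{eq:f}
0\le rf'(r)\le\omega(r)\le\min(1,\ga_N/r).
\end{equation}
Fix $\ell\in(0,1)$ and a smooth radial $\psi$ with $0\le\psi\le1$, equal to $0$ for $r\le2$ and to $1$ for $r\ge3$. Define
\begin{gather*}
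R=N^{-0.51},\qquad R'=N^{-0.49},\qquad f^>(r)=f(\max(r,R)),\qquad f^<=f/f^>,\\
\sigma=n\,\omega*\zeta_\ell-n\psi\,(\log f+\omega),\qquad\eta=-n\log f^>-\sigma,\\
V=-2\Delta\sigma,\qquad\varsigma=-n^2(\log f^>+\omega).
\end{gather*}

\begin{lemma}[Correlation profile]\label{lem:eta}
For large $N$, the function $\eta$ is supported in $\{r\le3\}$, $\Delta\eta$ is a measure of bounded mass, and
\[
-1\le\eta\le\frac C{r+R},\qquad|\nabla\eta|\le\frac C{(r+R)^2},\qquad|\nabla\sigma|\le\frac{Cr}{\ip r^3}.
\]
The fields $\nabla\eta$ and $\one_{r\ge R'}\nabla\eta$ have total variation at most $C\log N$. As $N\to\infty$,
\begin{itemize}
\item $\eta\to\eta_\ell:=Y*(g-g*\zeta_\ell)$ and $\nabla\eta\to\nabla\eta_\ell$ almost everywhere;
\item $\nabla\sigma\to\nabla Y*g*\zeta_\ell$ pointwise, and $V\to g*\zeta_\ell$ in $L^1\cap L^2$;
\item $\varsigma\to\frac12(Y*g)^2$ in $L^1(r\le1)$ and in $L^2(r\ge1)$.
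\end{itemize}
Moreover, $|\nabla\eta_\ell|\le C_0r^{-2}\one_{r\le2}$, and $\eps_\ell:=\ell+\|\eta_\ell\|_2\to0$ as $\ell\to0$.
\end{lemma}

\begin{proof}
The function $\sigma$ is radial and smooth, uniformly in $N$. It equals $Y*g_N*\zeta_\ell$ up to a term whose $k$-th derivatives are $O(N^{-1}\ip r^{-2-k})$, and it equals $-n\log f$ for $r\ge3$. For $r<R$ we have $\nabla\eta=-\nabla\sigma$. For $r\ge R$ we have $f\ge1/2$ and
\[
\nabla(\eta+\sigma)=-\frac{g_N(\{|y|\le r\})}{8\pi r^2f(r)}\,\frac xr .
\]
Both $g_N(\{|y|\le r\})$ and $1/f$ are monotone and bounded there. This gives the upper bounds, the bound on $\Delta\eta$ and the bound on the variation. Since $\omega$ is superharmonic, $-\log f\ge\omega\ge\omega*\zeta_\ell$. Hence $\eta\ge0$ for $r\ge R$, and $\eta\ge-CR^2$ for $r<R$. The limits follow from Newton's theorem and dominated convergence. For $\varsigma$ we use $0\le\varsigma\le Cr^{-2}$ for $r\ge R$, and $\int_{r<R}|\varsigma|\le CNR^2\to0$.
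\end{proof}

Let $\E$ denote the expectation for independent variables $x_j$ with law $\rho$. For a kernel $\sh$, let $\sh^\circ=\prod_j(1-\E_j)\sh$ be its centred part. Subscripts indicate variables, as in $\eta_{ij}=\eta(x_i-x_j)$. Sums over $i,j,k$ run over distinct indices. Our Jastrow factor is $FG$, where
\[
F=\prod_{i<j}f^<_{ij}\le1,\qquad G=e^{-J},\qquad J=\frac1n\sum_{i<j}\eta^\circ_{ij}.
\]

\subsection{Derivation of the effective evolution}

Put $E=\nabla\eta*\rho$, $b=-\nabla\log f^<$ and $W'=w+V-2\Delta\eta$. Note that $W'=W_N-\frac2n\Delta\varsigma$. We introduce the kernels
\begin{align*}
\st_{123}&=\nabla\eta_{12}\cdot\nabla\eta_{13},\qquad\tau_{23}=\E_1(1-\E_2)(1-\E_3)\st_{123},\\
\kappa_{12}&=4\nabla\eta_{12}\cdot\nabla\sigma_{12}+2|\nabla\sigma_{12}|^2+2\nabla\eta_{12}\cdot(E_1-E_2)+\kappa'_1+\kappa'_2,\\
\kappa'&=-|E|^2-2\varsigma*\Delta\rho+\ip{\rho,\varsigma*\Delta\rho},
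\end{align*}
and the operators
\begin{align*}
Z'&=-\Delta\eta*\rho-i\eta*\dot\rho+i\ip{\rho,\eta*\dot\rho}-2E\cdot\nabla,\\
Z&=Z'-W'*\rho+\tfrac12\ip{\rho,W'*\rho},\\
A_{12}&=w_{12}+V_{12}-2\tfrac{N-2}n\tau_{12}+2\nabla\eta_{12}\cdot(\nabla_1-\nabla_2)+Z_1+Z_2,\\
\cR&=2\sum_{i<j}b_{ij}\cdot\big(\nabla_i-\nabla_j-(\nabla_iJ-\nabla_jJ)\big)-\sum_{i,j,k}b_{ij}\cdot b_{ik}.
\end{align*}
By Lemmas \ref{lem:eta} and \ref{lem:Hartree}, with $r=|x_1-x_2|$,
\begin{equation}\label{eq:taukappa}
|\tau_{12}|\le C\gm^2(1+r^{-1}),\qquad|\kappa_{12}|\le C(\gm+r^{-1}\ip r^{-1}).
\end{equation}

\begin{lemma}[Conjugation by the Jastrow factor]\label{lem:conj}
For $\phi\in C^0_tH^2\cap C^1_tL^2$ we have
\begin{multline}\label{eq:conj}
(i\partial_t-H_N)FG\phi=FG\Big(i\partial_t-\sum_j(h_N)_j-\frac1n\sum_{i<j}A_{ij}-\frac1{n^2}\sum_{i<j}\kappa_{ij}\\
+\frac1{n^2}\sum_{i,j,k}\st^\circ_{ijk}-\cR\Big)\phi .
\end{multline}
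The partial expectation $\langle u_N|_2A_{12}|u_N\rangle_2$ vanishes.
\end{lemma}

\begin{proof}
Let $\mathcal J=J-\log F$, which lies in $W^{2,\infty}$. Then
\[
e^{\mathcal J}(K-i\partial_t)e^{-\mathcal J}=K-i\partial_t+i\dot J+2\nabla\mathcal J\cdot\nabla+\Delta\mathcal J-|\nabla\mathcal J|^2,
\]
and $\nabla_iJ=\frac1n\sum_{j\ne i}(\nabla\eta_{ij}-E_i)$. We have $-\log f=-\log f^<+(\eta+\sigma)/n$, and $b$ and $\nabla(\eta+\sigma)$ have disjoint supports. The scattering equation therefore reads
\[
v_N+2\Delta\Big(\frac\eta n-\log f^<\Big)-2|b|^2-\frac{2|\nabla\eta|^2}{n^2}=\frac Vn+\frac{4\nabla\eta\cdot\nabla\sigma+2|\nabla\sigma|^2}{n^2}.
\]
The other terms containing $b$ form $\cR$. The one-body terms in $i\dot J+2\nabla J\cdot\nabla+\Delta J$ form $\sum_jZ'_j$. The remaining diagonal terms of $-|\nabla J|^2$ are the terms of $\kappa$ that contain $E$. The off-diagonal terms are $-n^{-2}\sum(\tau_{jk}+\st^\circ_{ijk})$. Finally we add and subtract $W'*\rho-\frac12\ip{\rho,W'*\rho}$ for each particle and use $W'-W_N=-\frac2n\Delta\varsigma$. This gives \eqref{eq:conj}.

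The continuity equation $\dot\rho=-2\operatorname{div}\operatorname{Im}(\overline{u_N}\nabla u_N)$ gives
\begin{gather*}
\langle u_N|_2\,2\nabla\eta_{12}\cdot(\nabla_1-\nabla_2)|u_N\rangle_2=2E\cdot\nabla-\Delta\eta*\rho+i\eta*\dot\rho,\\
\ip{u_N,Z'u_N}=-i\ip{\rho,\eta*\dot\rho}.
\end{gather*}
The kernel $\tau$ is centred. So with $Z'$ in place of $Z$ the partial expectation of $A$ is $W'*\rho$, and the terms $Z-Z'$ cancel it.
\end{proof}

Let $\tau_\ell$ and $\kappa_\ell$ be the limits of $\tau$ and $\kappa$ as $N\to\infty$, and put
\[
A_\ell=(w+g*\zeta_\ell)_{12}-2\tau_\ell+2(\nabla\eta_\ell)_{12}\cdot(\nabla_1-\nabla_2).
\]
For $e,e'\perp u_0$ write $e_t=S(t)e$ and $e'_t=S(t)e'$. Define a kernel $B$, an operator $X$, a symmetric bilinear form $D$ and a number $c$ by
\begin{align*}
\ip{e\otimes e',B}&=\ip{e_t\otimes e'_t,A_\ell\,u\otimes u},&\ip{e,Xe'}&=\ip{e_t\otimes u,A_\ell\,u\otimes e'_t},\\
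D(e\otimes e')&=\ip{u\otimes u,A_\ell\,e_t\otimes e'_t},&c&=\tfrac12\ip{u\otimes u,\kappa_\ell\,u\otimes u}.
\end{align*}
The effective generator on $\cF_+(0)$ is
\[
\bL(t)=c+\frac12\iint B(x,y)a^\dagger(x)a^\dagger(y)+{\rm d}\Gamma(X)+\frac12\iint D(x,y)a(x)a(y).
\]
It depends only on $w,g,u_0$ and $\ell$, and it is not symmetric. We will apply it only to vectors built from finitely many modes.

\subsection{Gaussian solutions of the effective equation}

Call $\chi(t)$ \emph{admissible} if it is a $C^1$ map into $\bigoplus_{k\le M}\bigotimes_{\rm sym}^k\mathfrak E$ with $\|\dot\chi\|\le C\gm$. Here $M<\infty$, and $\mathfrak E$ is a finite-dimensional subspace of $\{u_0\}^\perp\cap H^4$, contained in $W^{2,1}$ in case (ii).

\begin{lemma}[Approximate solutions]\label{lem:gauss}
There is $\tau_*>0$, independent of $\ell$, with the following property. Let $\cI'\subset\cI$ be an interval with $\int_{\cI'}\gm\le\tau_*$, and let $s\in\cI'$, $\xi_0\perp u_0$ and $\eps>0$. Then there is an admissible $\chi$ on $\cI'$, depending only on these data and on $\bL$, such that
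\[
\|\chi(s)-\se(\xi_0)\|\le\eps,\qquad\|2^\cN\chi(t)\|\le C_{\xi_0}\sM,\qquad\int_{\cI'}\|2^\cN(i\partial_t-\bL)\chi\|\le\eps\sM .
\]
Here $\sM=\sup_{\cI'}|\ip{\Omega,\chi}|\in[1,\infty)$, and $C_{\xi_0}$ depends only on $\xi_0$.
\end{lemma}

\begin{proof}
{\bf Bounds on the coefficients.} Let $\mathcal B=(g*\zeta_\ell)(x-y)u(x)u(y)$. We have
\begin{equation}\label{eq:coeff}
\|X\|+\|D\|_{\rm op}+\|B-(S^*)^{\otimes2}\mathcal B\|_2\le C_0\gm,\qquad\|B\|_2+|c|\le C\gm .
\end{equation}
Indeed, the terms with $w$ and $\tau_\ell$ are Hilbert--Schmidt. In $X$ and $D$ we move the derivatives off $e_t,e_t'$ by parts, and we use that $g*\zeta_\ell$, $\nabla\eta_\ell$ and $\Delta\eta_\ell$ have mass at most $C_0$. In $B$ we use that $(\nabla_1-\nabla_2)u\otimes u$ vanishes on the diagonal and that $\|r\nabla\eta_\ell\|_2\le C_0$. The projection orthogonal to $u$ changes $\mathcal B$ by $O(\gm)$ in $L^2$.

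For $\lambda\ge1$ let $\beta=(\lambda-\Delta_x-\Delta_y)^{-1}\mathcal B$. The inequality $\|\varphi\|_\infty\le C_0\lambda^{-1/4}\|(\lambda-\Delta)\varphi\|_2$ on $\R^3$ gives, by duality, $\|\beta\|_2+\|\dot\beta\|_2\le C_0\lambda^{-1/4}\gm$. Also
\[
(S^*)^{\otimes2}\mathcal B=-i\partial_t\big((S^*)^{\otimes2}\beta\big)+O(\lambda\|\beta\|_2+\|\dot\beta\|_2).
\]
With $\lambda=1/\tau_*$ we obtain $\|\int_s^tB\|_2\le C_0\tau_*^{1/4}$ for $t\in\cI'$.

{\bf The Riccati equation.} As in the pair excitation method \cite{GMM}, consider
\[
\chi=\exp\Big(\gamma+a^\dagger(\xi)+\frac12\iint k(x,y)a^\dagger(x)a^\dagger(y)\Big)\Omega .
\]
Since $a(x)\chi=(\xi(x)+a^\dagger(k(x,\cdot)))\chi$, the equation $i\dot\chi=\bL\chi$ formally amounts to
\begin{gather}
i\dot k=B+(X_1+X_2)k+kDk,\qquad i\dot\xi=X\xi+kD\xi,\label{eq:riccati}\\
i\dot\gamma=c+\tfrac12D(k+\xi\otimes\xi).\label{eq:gamma}
\end{gather}
For small $\tau_*$, the contraction principle solves \eqref{eq:riccati} on $\cI'$ with $k(s)=0$, $\xi(s)=\xi_0$, $\|k\|_2\le1/20$ and $\|\xi\|\le2\|\xi_0\|$. The term of order $(j,l)$ in $(k,\xi)$ of $e^{-\gamma}\chi$ has norm at most $(2\|k\|_2)^j(\sqrt2\|\xi\|)^l/\sqrt{l!}$. Hence $\|3^\cN\chi\|\le C_{\xi_0}|e^\gamma|$.

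Let $\Pi$ project onto a large space $\mathfrak E$. Replace $(k,\xi)$ by $(\Pi^{\otimes2}k,\Pi\xi)$, and only then define $\gamma$ by \eqref{eq:gamma} with $\gamma(s)=0$. Then $|\dot\gamma|\le C\gm$, and
\[
(i\partial_t-\bL)\chi=\Big(a^\dagger(\xi')+\frac12\iint k'a^\dagger a^\dagger\Big)\chi ,
\]
where $k',\xi'$ are the errors made in \eqref{eq:riccati}. By \eqref{eq:coeff} and dominated convergence, they tend to zero in $L^1(\cI';L^2)$ as $\Pi\uparrow1$. Finally we truncate $\chi$ to $\cN\le M$. By the bound on $\|3^\cN\chi\|$, the additional errors vanish as $M\to\infty$.
\end{proof}

\section{Convergence of the fluctuations}\label{sec:conv}

\subsection{Statement involving the Jastrow factor}

Let $\cS_N(t)=S_N(t)^{\otimes N}U_N[u_0]^*$. For an admissible $\chi$ put
\[
\phi(t)=\cS_N(t)\chi(t),\qquad\tPsi(t)=FG\phi(t).
\]
Then $\phi$ has at most $M$ excitations, meaning that $\psi_k=0$ for $k>M$ in \eqref{eq:expansion} with $\varphi=u_N(t)$. Moreover $(i\partial_t-\sum_j(h_N)_j)\phi=\cS_Ni\dot\chi$.

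\begin{proposition}[Consistency]\label{prop:main}
Let $\ell$ be small enough. For every admissible $\chi$ we have, uniformly in $s$ and $t$,
\begin{align}
\|\tPsi(t)-\phi(t)\|&\le C_0\eps_\ell^{1/4}\|2^\cN\chi(t)\|+o(1),\label{eq:close}\\
\|\tPsi(t)-e^{-i(t-s)H_N}\tPsi(s)\|&\le C_0\Big|\int_s^t\|2^\cN(i\partial_t-\bL)\chi\|\Big|+o(1).\label{eq:consistent}
\end{align}
\end{proposition}

Let $e_1,\dots,e_p$ be an orthonormal basis of $\mathfrak E$, put $e_0=u_0$, and set
\[
\varpi(x)=\sum_{l=0}^p\sum_{|\alpha|\le2}\sup_{|y-x|\le1}|\partial^\alpha S_N(t)e_l(y)|^2 .
\]
By Lemma \ref{lem:Hartree} and the local Sobolev inequality, $\|\varpi\|_1\le C$ and $\|\varpi\|_\infty\le C\gm^2$. Norms $\|\sh\|_q$ of translation-invariant kernels are taken in the relative variables.

\subsection{Bounds on the Jastrow factor}

Let $\nu$ be the number of triples of particles of diameter at most $C_1R'$. The numerical constant $C_1$ is fixed in Lemma \ref{lem:three}.

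\begin{lemma}[Conditional moments]\label{lem:moments}
Let $\ell$ be small and $m$ fixed. For large $N$ and all values of $x_1,\dots,x_m$, the conditional expectation $\E'=\E[\,\cdot\,|x_1,\dots,x_m]$ satisfies
\[
\E'G^8\le C_0,\qquad\E'|G-1|^4\le C_0\eps_\ell,\qquad\E'\nu^8\le CN^{0.48}.
\]
\end{lemma}

Bounds like the first one are known for modulated partition functions \cite{JW,WZ,DGR}. We give a short proof of the conditional version needed here.

\begin{proof}
We have $\sup_x\|\eta^\circ(x,\cdot)\|_{L^2(\rho)}\le\epsilon:=C_0\eps_\ell$, and $\eta^\circ\ge-2$ for small $\ell$. The pairs of fixed variables contribute $O(m^2/(NR))=o(1)$ to $J$. The rest of $J$ is $\sum_{j>m}J_j$, with $J_j=\frac1n\sum_{i<j}\eta^\circ_{ij}\ge-2$. These are martingale differences with conditional variances $\|\Sigma_j\|^2/n^2$, where $\Sigma_j=\sum_{i<j}\eta^\circ(x_i,\cdot)\in L^2(\rho)$.

Since $e^{-y}\le1-y+C_0y^2$ for $y\ge-32$, the products of $\exp(-16J_j-C_0\|\Sigma_j\|^2/n^2)$ form a supermartingale. The Cauchy--Schwarz and Jensen inequalities give
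\[
\big(\E'e^{-8\sum J_j}\big)^2\le\E'\exp\Big(\frac{C_0}{n^2}\sum_j\|\Sigma_j\|^2\Big)\le\max_j\E'e^{C_0\|\Sigma_j\|^2/n}.
\]
Up to a vector of norm at most $m\epsilon$, $\Sigma_j$ is a sum of independent centred vectors of norm at most $\epsilon$. By the bounded differences inequality, the norm of this sum exceeds $\sqrt N\epsilon(1+y)$ with probability at most $e^{-y^2/2}$. This proves the first bound for small $\epsilon$. The second follows from $|G-1|^4\le|J|(1+G)^4$ and $\E'J^2\le C_0\epsilon^2$.

For the third, expand $\nu^8$ and split the union of the eight triples into connected components. In a component containing a fixed variable, each free variable contributes $CNR'^3\le1$. A component of $k\ge3$ free variables contributes $CN^kR'^{3(k-1)}\le CN^{0.06}$.
\end{proof}

The next lemma is a finite-$N$ analogue of Nelson's hypercontractive bound \cite{Nelson}.

\begin{lemma}[Weights on states with few excitations]\label{lem:weight}
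Let $\sG\ge0$ be symmetric, with $\E[\sG^4|x_I]\le\Lambda^4$ everywhere whenever $|I|\le M$. If $N\ge2M$ and $\Psi\in\gH^N$ has at most $M$ excitations, then
\[
\|\sG\Psi\|\le2\Lambda\,\|2^\cN U_N[u_N]\Psi\|.
\]
\end{lemma}

\begin{proof}
Suppose first that only one $\psi_k$ occurs in \eqref{eq:expansion}, and let $\Psi_I=\psi_k(x_I)\prod_{j\notin I}u_N(x_j)$. Then
\[
\|\sG\Psi\|^2=\sum_{l=0}^k\binom kl\binom{N-k}l\ip{\Psi_I,\sG^2\Psi_{I'}},\qquad|I\setminus I'|=l .
\]
Fix the variables $y=x_{I\cap I'}$ and put $\varphi=\psi_k(y,\cdot)/u_N^{\otimes l}$ where $u_N^{\otimes l}\neq0$. The integral over the other variables is $\E[\sG^2\,\overline{\varphi(x_{I\setminus I'})}\varphi(x_{I'\setminus I})\,|\,y]$. The last product is centred in each of its $2l$ variables, and its $L^2$ norm is at most $\|\psi_k(y,\cdot)\|^2$. Its copies on the $\binom{N-k+l}{2l}$ different sets of variables are orthogonal, and they have the same pairing with $\sG^2$. Bessel's inequality gives
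\[
|\ip{\Psi_I,\sG^2\Psi_{I'}}|\le\binom{N-k+l}{2l}^{-1/2}\Lambda^2\|\psi_k\|^2 .
\]
Since $\binom{N-k}l^2\le4^l\binom{N-k+l}{2l}$, we get $\|\sG\Psi\|^2\le3^k\Lambda^2\|\psi_k\|^2$. The general case follows from the triangle inequality and $\sum_k(3/4)^k=4$.
\end{proof}

By Lemma \ref{lem:moments}, we may apply this with
\begin{equation}\label{eq:choices}
(\sG,\Lambda)=(G,C_0)\qquad\text{or}\qquad(\sG,\Lambda)=((1+\nu)G,CN^{0.06}).
\end{equation}
We may also apply it after freezing $x_1,\dots,x_m$, because the resulting slices of $\phi$ still have at most $M$ excitations. Let $\phi'$ be one of
\[
\phi,\qquad\nabla_1\phi,\qquad\phi'_{12}:=\one_{|x_1-x_2|\le1}\,|x_1-x_2|^{-1}(\nabla_1-\nabla_2)\phi .
\]
The function $\phi$ is built from the modes $S_Ne_l$, and $(\nabla_1-\nabla_2)\phi$ vanishes at $x_1=x_2$ by symmetry. Hence, for $2\le m\le6$,
\begin{equation}\label{eq:marginal}
\int\sG^2|\phi'|^2\,dx_{m+1}\cdots dx_N\le C\Lambda^2\varpi(x_1)\cdots\varpi(x_m).
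\end{equation}

\begin{proof}[Proof of \eqref{eq:close}]
We have $(1-F)^2\le\sum_{i<j}(\omega\one_{r<R})_{ij}$. So \eqref{eq:marginal} and \eqref{eq:f} give $\|(1-F)G\phi\|^2\le CNR^2\to0$. For $(G-1)\phi$ we use Lemmas \ref{lem:moments} and \ref{lem:weight}.
\end{proof}

\subsection{Bounds on the remainders}

Write $\|\sh\|_*^2=\int|\sh|^2\varpi^{\otimes k}$ for a kernel of $k$ variables. The maps $\E_j$ are bounded for this norm, because $\rho\le\varpi$.

\begin{lemma}[Quadratic part]\label{lem:quad}
If $\sh$ is centred in each of its $k\le3$ variables, then
\begin{equation}\label{eq:centred}
\Big\|\sum\sh_{i_1\dots i_k}\phi\Big\|\le CN^{k/2}\|\sh\|_* .
\end{equation}
Moreover, $\big(\frac1n\sum_{i<j}A_{ij}+\frac1{n^2}\sum_{i<j}\kappa_{ij}\big)\phi-\cS_N\bL\chi$ has norm at most $C\gm$, and it tends to zero for each $t$.
\end{lemma}

\begin{proof}
Use second quantization in an orthonormal basis that starts with $S_Ne_0=u_N,\dots,S_Ne_p$. Only these $p+1$ modes can be annihilated. The operators $a_0,a_0^\dagger$ are at most $\sqrt N$, and all the others are bounded on the vectors considered. The creation part of each term is controlled by the $L^2$ norm of the function it creates. For a centred kernel, no variable can carry the index $0$ on both sides. So at most $k$ operators have the index $0$, which gives \eqref{eq:centred}.

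By \eqref{eq:centred} and \eqref{eq:taukappa}, $n^{-2}\sum\kappa_{ij}\phi=\frac12(\E\kappa)\phi+O(N^{-1/2}\gm)$, and $\frac12\E\kappa\to c$.

Next, $A$ maps the symmetric products of the modes $S_Ne_l$ to functions of norm at most $C\gm$. For the drift term this holds because $\nabla_1-\nabla_2$ of such a product vanishes on the diagonal and $\|r\nabla\eta\|_2\le C$. So the terms of $\frac1n\sum A_{ij}$ with three or four nonzero indices are $O(N^{-1/2}\gm)$. By Lemma \ref{lem:conj}, all terms in which one variable carries the index $0$ on both sides vanish. What remains are the pair creation, exchange and pair annihilation terms, to which $Z_1+Z_2$ does not contribute. In them, $a_0^2/n$, $a_0^\dagger a_0/n$ and $(a_0^\dagger)^2/n$ act as $1+O(1/N)$ in the excitation representation. Their coefficients converge to $B$, $X$ and $D$, by Lemmas \ref{lem:eta} and \ref{lem:Hartree} and dominated convergence.
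\end{proof}

The next lemma is the only information we use about exact solutions.

\begin{lemma}[A priori estimate]\label{lem:apriori}
Let $\Xi\in\gH^N$ satisfy $\|\Xi\|\le C$ and $\|H_N\Xi\|\le CN$. For every translation-invariant kernel $\sh\ge0$ of three variables,
\[
\int|\Xi|\,G|\phi|\sum_{i,j,k}\sh_{ijk}\le C\gm\big(N^3\|\sh\|_1+N^{5/2}\|\sh\|_{6/5}\big).
\]
\end{lemma}

\begin{proof}
Let $H^+=K+\sum_{i<j}(v_N)_{ij}$. By \eqref{eq:w} and symmetry,
\[
\|(H_N-H^+)\Xi\|\le CN(1+\|H^+\Xi\|/N)^{1/2},
\]
so $\|H^+\Xi\|\le CN$. Thus $\Xi=(1+H^+/N)^{-1}\Xi'$ with $\|\Xi'\|\le C$. Since $v_N\ge0$, we have the pointwise bound $|\Xi|\le\mathcal G|\Xi'|$, where $\mathcal G=(1+K/N)^{-1}$.

We may take $\sh$ symmetric. Let $\mathsf H=\sum\sh_{ijk}$ and $\varphi=G|\phi|$. The kernel of $\mathcal G^2$ is positive and symmetric, and $2\varphi(\mathbf x)\varphi(\mathbf y)\le\varphi(\mathbf x)^2+\varphi(\mathbf y)^2$. Therefore
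\[
\|\mathcal G\mathsf H\varphi\|^2\le\int\varphi^2\,\mathsf H\,\mathcal G^2\mathsf H .
\]
Here $\mathcal G^2\mathsf H=\sum\tilde\sh_{ijk}$, with $\tilde\sh=(1-\Delta/N)^{-2}\sh$ on the space $\R^6$ of relative variables. We use \eqref{eq:marginal} and sort the pairs of triples by the number of shared indices. Each case carries a factor $C\gm^2$.
\begin{itemize}
\item At most one shared index gives $N^6\|\sh\|_1^2$.
\item Two shared indices give $N^4\cdot N^{3/2}\|\sh\|_1^2$, since the kernel of $(1-2\Delta/N)^{-2}$ on $\R^3$ is bounded by $CN^{3/2}$.
\item Three shared indices give $N^3\ip{\sh,\tilde\sh}\le N^5\|\Delta^{-1}\sh\|_2^2\le CN^5\|\sh\|_{6/5}^2$, by Sobolev's inequality in $\R^6$.\qedhere
\end{itemize}
\end{proof}

\begin{lemma}[Short distances]\label{lem:near}
For $\Xi$ as in Lemma \ref{lem:apriori} and $(\sG,\Lambda)$ as in \eqref{eq:choices},
\[
|\ip{\Xi,FG\cR\phi}|\le o(1)\gm,\qquad\|F\sG\cR\phi\|\le C\Lambda\sqrt N\gm .
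\]
\end{lemma}

\begin{proof}
Let $d=|\nabla f^<|$ and $d^+=d+|\nabla\eta|/n$. By \eqref{eq:f}, $d\le2\min(r^{-1},\ga_Nr^{-2})\one_{r<R}$. Hence
\begin{equation}\label{eq:d}
\|d\|_1\le\frac{CR}N,\qquad\|d\|_{6/5}\le\frac{CR^{1/2}}N,\qquad\|d^+\|_1+\|d^+\|_2^2\le\frac CN .
\end{equation}
The factor $F$ cancels the denominators in $b$, so that $F|b_{12}|\le d_{12}$ and $F|b_{12}||b_{13}|\le d_{12}d_{13}$. Also
\[
(\nabla_1-\nabla_2)J=\frac2n\nabla\eta_{12}-(E_1-E_2)+\frac1n\sum_{k\ge3}(\nabla\eta_{1k}-\nabla\eta_{2k}),
\]
and the first two terms are $O(|x_1-x_2|)$ when $|x_1-x_2|<R$. Consequently
\begin{gather*}
|F\cR\phi|\le C\sum_{i<j}(rd)_{ij}\big(|\phi|+|\phi'_{ij}|\big)+C\sum_{i,j,k}\sh_{ijk}|\phi|,\\
\sh_{123}=d_{12}d_{13}+n^{-1}d_{12}|\nabla\eta_{13}-\nabla\eta_{23}| .
\end{gather*}

Multiply the first sum by $\sG$ and expand its square, using $2|\phi'_{ij}||\phi'_{kl}|\le|\phi'_{ij}|^2+|\phi'_{kl}|^2$ and \eqref{eq:marginal}. Its norm is at most
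\[
C\Lambda\gm(N^2\|rd\|_1+N\|rd\|_2)\le C\Lambda\gm(NR^2+R^{1/2})=o(1)\Lambda\gm .
\]

For the second sum, let $|z|\le R$. By Lemma \ref{lem:eta}, $\nabla\eta(\cdot+z)-\nabla\eta$ has $L^1$ norm at most $CR\log N$ and $L^\infty$ norm at most $CR^{-2}$. Its $L^{6/5}$ norm is therefore at most $CR^{1/2}\log N$. Thus
\[
N^3\|\sh\|_1\le CNR^2\log N\to0,\qquad N^{5/2}\|\sh\|_{6/5}\le CN^{1/2}R\log N\to0,
\]
and Lemma \ref{lem:apriori} gives the first claim.

For the second claim, expand the square and use \eqref{eq:marginal}:
\[
\Big\|\sG\sum\sh_{ijk}\phi\Big\|\le C\Lambda\gm\big(N^3\|\sh\|_1+N^2\max\|\sh^{(2)}\|_2+N^{3/2}\|\sh\|_2\big),
\]
where $\sh^{(2)}$ runs over the integrals of $\sh$ in one variable. Since $\sh\le d^+_{12}(d^+_{13}+d^+_{23})$, Young's inequality and \eqref{eq:d} give $\|\sh^{(2)}\|_2\le CN^{-3/2}$ and $\|\sh\|_2\le C/N$.
\end{proof}

The three-body term in \eqref{eq:conj} need not be small. Its large part comes from triples of diameter about $N^{-1/2}$, and it is a Laplacian.

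\begin{lemma}[Three-body term]\label{lem:three}
There is a time-independent symmetric function $\Theta$ such that
\[
\Big\|\Big(\frac1{n^2}\sum\st^\circ_{ijk}+\Delta\Theta\Big)\phi\Big\|\le o(1)\gm,\qquad|\Theta|\le CN^{-0.94}\nu,\qquad\|\nabla\Theta\cdot\nabla\tPsi\|\le o(1)\gm .
\]
\end{lemma}

\begin{proof}
Write $\nabla\eta=\mathsf p+\mathsf q$, with $\mathsf p=\one_{r<R'}\nabla\eta$. Only the symmetrization of $\st$ matters. Exchanging $x_1$ and $x_2$ in the mixed term, we may replace $\st$ by
\[
\mathsf p_{12}\cdot\mathsf p_{13}+\mathsf p_{12}\cdot(\mathsf q_{13}-\mathsf q_{23})+\mathsf q_{12}\cdot\mathsf q_{13}.
\]
The last term has $L^2$ norm $\|\mathsf q\|_2^2\le C/R'$. By Lemma \ref{lem:eta}, $\|\mathsf q(\cdot+z)-\mathsf q\|_2^2\le CR'^{-2}|z|\log N$ and $\int r|\mathsf p|^2\le C\log N$. So the middle term has $L^2$ norm at most $C(\log N)/R'$.

Let $\mathsf g$ be the fundamental solution of $-\Delta$ on $\R^6$, smoothly cut off at radius $R'$. Then $-\Delta\mathsf g=\delta_0-\mathsf k$, with $|\mathsf k|\le CR'^{-6}$. Put $\theta=\mathsf g*(\mathsf p_{12}\cdot\mathsf p_{13})$ and $\Theta=n^{-2}\sum\theta_{ijk}$. The kernel $\theta$ is supported on triples of diameter at most $C_1R'$, and
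\[
|\theta|\le CR^{-4}R'^2,\qquad|\nabla\theta|\le CR^{-4}R',\qquad|\Delta\theta|\le CR^{-4}.
\]
This gives the bound on $|\Theta|$. Moreover, $\mathsf p_{12}\cdot\mathsf p_{13}+\Delta\theta$ has $L^2$ norm at most $\|\mathsf k\|_2\|\mathsf p\|_1^2\le C/R'$. By \eqref{eq:centred},
\[
\Big\|\frac1{n^2}\sum(\st+\Delta\theta)^\circ_{ijk}\phi\Big\|\le C\gm N^{-1/2}\frac{\log N}{R'}=o(1)\gm .
\]
The difference $\Delta\theta-(\Delta\theta)^\circ$ is a sum of centred kernels of two, one and no variables (Hoeffding's decomposition). By \eqref{eq:centred}, they contribute at most $C\gm$ times
\[
R^{-4}R'^{9/2},\qquad N^{1/2}R^{-4}R'^6,\qquad N\|\theta\|_1\le CNR^{-4}R'^8 .
\]
In the last case we moved $\Delta$ onto $\rho^{\otimes3}$. All three quantities tend to zero, which proves the first claim.

Let $\nu_i$ be the number of triples counted by $\nu$ that contain $i$. Then $|\nabla_i\Theta|\le CN^{-0.45}\nu_i$ and $\sum_i\nu_i=3\nu$. Let $\one_{123}$ be the indicator that $\{1,2,3\}$ is such a triple. By the Cauchy--Schwarz inequality and symmetry,
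\[
\|\nabla\Theta\cdot\nabla\tPsi\|^2\le CN^{2.1}\int\nu\,\one_{123}|\nabla_1\tPsi|^2 .
\]
We have $|\nabla_1\tPsi|\le CG(|\nabla_1\phi|+|\phi|+|\phi|\sum_jd^+_{1j})$. By \eqref{eq:marginal} and \eqref{eq:d}, the right side is therefore at most
\[
CN^{2.22}\gm^2\Big(R'^6\big(1+N\|d^+\|_2^2+N^2\|d^+\|_1^2\big)+R'^3\|d^+\|_2^2\Big)\le CN^{-0.25}\gm^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of \eqref{eq:consistent}]
Let $\mathsf r=(i\partial_t-H_N)\tPsi$. By \eqref{eq:conj}, $\mathsf r=FG\phi_1-FG\cR\phi$, where $\phi_1$ has at most $M+3$ excitations. By Lemma \ref{lem:quad},
\[
\|\phi_1\|\le C\gm(1+N^{-1/2}\|\nabla\eta\|_2^2)\le CN^{0.01}\gm .
\]
Lemmas \ref{lem:weight} and \ref{lem:near} give $\|\mathsf r\|\le C\sqrt N\gm$ and $\|\nu\mathsf r\|\le CN^{0.56}\gm$. Hence $\|\Theta\mathsf r\|\le o(1)\gm$, and likewise $\|\Theta\tPsi\|=o(1)$. We also have $\|\partial_t\tPsi\|\le CN$, because $|\dot J|\le CN$ and $\|\dot\phi\|\le CN$. Therefore $\|H_N\tPsi\|\le CN$.

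Now
\[
(i\partial_t-H_N)(\Theta\tPsi)=\Theta\mathsf r+(\Delta\Theta)\tPsi+2\nabla\Theta\cdot\nabla\tPsi .
\]
Combining this with \eqref{eq:conj} and Lemmas \ref{lem:weight}, \ref{lem:quad} and \ref{lem:three}, we obtain
\begin{equation}\label{eq:residual}
(i\partial_t-H_N)(1+\Theta)\tPsi=FG\,\cS_N(i\partial_t-\bL)\chi-FG\cR\phi+\mathsf r_1 .
\end{equation}
Here $\|\mathsf r_1\|\le C\gm$ and $\|\mathsf r_1\|\to0$ for each $t$, so $\int\|\mathsf r_1\|\,dt\to0$.

Fix $s,t$, and let $\Xi(\cdot)$ be the exact solution with $\Xi(t)=\tPsi(t)-e^{-i(t-s)H_N}\tPsi(s)$. It satisfies the hypotheses of Lemma \ref{lem:apriori} at all times. We have
\[
\|\Xi\|^2=\Big[\ip{\Xi,(1+\Theta)\tPsi}\Big]_s^t+o(1)=-i\int_s^t\ip{\Xi,(i\partial_t-H_N)(1+\Theta)\tPsi}+o(1).
\]
Insert \eqref{eq:residual}, and use Lemma \ref{lem:weight} for the first term and Lemma \ref{lem:near} for the second. Since $\gm$ is integrable on $\cI$, this yields
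\[
\|\Xi\|^2\le C_0\|\Xi\|\,\Big|\int_s^t\|2^\cN(i\partial_t-\bL)\chi\|\Big|+o(1)
\]
uniformly in $s$ and $t$, and \eqref{eq:consistent} follows.
\end{proof}

\subsection{Proof of the main result}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
{\bf Bounded potentials.} The operators
\[
\bV_N(t,s)=\cS_N(t)^*e^{-i(t-s)H_N}\cS_N(s)
\]
are contractions on $\cF_+(0)$. They satisfy $\bV_N(t,s)\bV_N(s,s')=\bV_N(t,s')$ and $\bV_N(t,s)^*=\bV_N(s,t)$. Take $\cI',s,\xi_0,\eps$ and $\chi$ as in Lemma \ref{lem:gauss}. Proposition \ref{prop:main} gives
\[
\limsup_{N\to\infty}\ \sup_{t\in\cI'}\|\bV_N(t,s)\se(\xi_0)-\chi(t)\|\le C_0(1+C_{\xi_0})(\eps_\ell^{1/4}+\eps)\sM .
\]
Since $\sM\le\sup_t\|\chi(t)\|$, this first shows that $\sM\le2\|\se(\xi_0)\|$ when $\ell$ and $\eps$ are small. It then shows that $\bV_N(t,s)\se(\xi_0)$ is a Cauchy sequence, uniformly in $t\in\cI'$. The limit is a uniform limit of the vectors $\chi(t)$. So it depends only on $w,g,u_0$, and its range over $t\in\cI'$ is precompact.

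The vectors $\se(\xi_0)$ span a dense subspace, and $\cI$ is a finite union of intervals $\cI'$, also in case (ii). Hence $\bV_N(t,0)$ converges strongly, uniformly on $\cI$, to an isometry $\bV(t)$ with precompact orbits. The adjoints converge strongly too, so $\bV(t)$ is unitary. Finally,
\[
U_N[u_N(t)]e^{-itH_N}U_N[u_0]^*=\Gamma(S_N(t))\bV_N(t,0),
\]
and $\sup_\cI\|S_N-S\|\to0$ by Lemma \ref{lem:Hartree}. This proves (i), (ii) and \eqref{eq:compact}, with $\bU(t)=\Gamma(S(t))\bV(t)$.

{\bf Unbounded potentials and hard cores.} It suffices to prove the convergence along an arbitrary sequence of times $t_N\in\cI$. By density we may take $\Psi_N(0)=U_N[u_0]^*\Phi_0$, with $\Phi_0$ a polynomial in finitely many $H^4$ modes. The two-particle marginal of $|\Psi_N(0)|^2$ is then at most $C\varpi\otimes\varpi$. So the configurations with a pair at distance at most $\ga_N$ have probability $O(N^2\ga_N^3)\to0$.

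The form domain of $H_N$ contains $\prod_{i<j}f_N(x_i-x_j)$ times any symmetric test function, and $f_N>0$ for $|x|>\ga_N$. Hence $\Psi_N(0)$ lies within $o(1)$ of the closure of the form domain. Fix $N$ and replace $v_N$ by $\min(v_N,m)$. As $m\to\infty$, the propagators converge strongly on this closure, by monotone convergence of forms \cite{Simon}. The effective potentials converge weakly to $g_N$, and the condensates converge to $u_N$ by Lemma \ref{lem:Hartree}. Choose $m=m_N$ so large that all these differences at time $t_N$ are negligible. The bounded potentials $\min(v_N,m_N)$ satisfy \eqref{eq:v} with the same $g$, and the previous step applies to them.

{\bf Identification of the limit.} Let $\bU^{(\eps)}$ be the limit dynamics associated with $g_\eps$, and take $v_N=g_\eps/n$. Then $N(g_\eps-g_N)\to g_\eps(Y*g_\eps)$ in $L^1$. By Lemma \ref{lem:comp},
\[
U_N[u_\eps(t)]\Psi_N(t)\to e^{i\int_0^t\mathcal E_\eps}\bU^{(\eps)}(t)\Phi_0 .
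\]
Comparing with \eqref{eq:LNS}, we find $\bU^{(\eps)}(t)=e^{-i\int_0^t\mathcal E_\eps}\bU_\eps(t)$.

Now fix $t$, $\Phi_0$ and a sequence $\eps_k\to0$. Choose $N_k\uparrow\infty$ so that, for the potential $g_{\eps_k}/(N_k-1)$, the excitation vector at time $t$ is within $1/k$ of $\bU^{(\eps_k)}(t)\Phi_0$, and $\|g_{N_k}-g_{\eps_k}\|_1\le1/k$. This diagonal sequence of potentials satisfies \eqref{eq:v} with limit $g$. By (i), $\bU^{(\eps_k)}(t)\Phi_0\to\bU(t)\Phi_0$, which proves (iii).
\end{proof}

\appendix
\section{The condensate equation}

\begin{lemma}\label{lem:Hartree}
Let $g_N\rightharpoonup g$ be positive even measures with bounded masses and supports, and let $u_0\in H^4$. Then $u_N$ and $u$ are global $H^4$ solutions. For $e\in H^4$, we have $S_N(t)e\to S(t)e$ in $H^4$, locally uniformly in $t$. In both cases of Theorem \ref{thm:main}, $\sup_\cI\|S_N-S\|\to0$, and for large $N$
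\[
\|S_N(t)e\|_{H^4}\le C,\qquad\|S_N(t)e\|_{W^{2,\infty}}\le C\gm(t)\qquad(t\in\cI),
\]
provided that $e\in W^{2,1}$ in case (ii). The same bounds hold for $S(t)$.
\end{lemma}

\begin{proof}
By \eqref{eq:w}, $\|w*(\varphi\varphi')\|_\infty\le C\|\varphi\|_{H^1}\|\varphi'\|_2$. Hence the nonlinearity is a bounded trilinear map on $H^4$, and by interpolation
\[
\|(W_N*|u_N|^2)u_N\|_{H^4}\le C(\|u_N\|_\infty^2+\|u_N\|_{H^1}^2)\|u_N\|_{H^4}.
\]
Conservation of energy bounds the $H^1$ norm. The gradient of the nonlinearity is then bounded in $L^{6/5}+L^2$. The endpoint Strichartz estimate \cite{KT} bounds $u_N$ in $L^2_{\rm loc}W^{1,6}\subset L^2_{\rm loc}L^\infty$, and Gronwall's lemma gives global $H^4$ bounds. Since $\hat g_N\to\hat g$ pointwise and boundedly, $(g_N-g)*|u|^2\to0$ in $H^4$, locally uniformly in time. Gronwall's lemma then gives the convergence of $u_N$ and of $S_Ne$. This settles case (i).

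In case (ii) the $W_N$ are measures of bounded mass, and
\begin{gather*}
\|(W_N*|u_N|^2)u_N\|_{H^4}\le C\|u_N\|_\infty^2\|u_N\|_{H^4},\\
\|(W_N*|u_N|^2)e\|_{H^4\cap W^{2,1}}\le C\|u_N\|_\infty\|u_N\|_{H^4}\|e\|_{H^4}.
\end{gather*}
We use a bootstrap in the manner of \cite{LS,GM}. As long as $\int_0^t\|u_N\|_\infty^2\le1+\int_0^\infty\|u\|_\infty^2$, the $H^4$ norm stays bounded. For $t\ge2L$, the function $y=\|u_N\|_{W^{2,\infty}}$ then satisfies
\[
y(t)\le Ct^{-3/2}+C\int_0^{t-L}(t-s)^{-3/2}y(s)\,ds+C\int_{t-L}^t\|u_N(s)\|_\infty\,y(s)\,ds .
\]
Let $y^*(t)=\sup_{s\le t}\ip s^{3/2}y(s)$. For $t\ge T_1\ge L\ge1$ it follows that
\[
y^*\le CT_1^{3/2}+Cy^*\Big(L^{-1/2}+L^{1/2}\Big(\int_{T_1}^t\|u_N\|_\infty^2\Big)^{1/2}\Big).
\]
Choose $L$ large and $\epsilon\le1/2$ small, so that the coefficient of $y^*$ is at most $1/2$ whenever the integral is at most $\epsilon$. Choose $T_1$ with $\int_{T_1}^\infty\|u\|_\infty^2\le\epsilon/4$, and put $y_1=2CT_1^{3/2}$. Then choose $T_2\ge T_1$ with $y_1^2\int_{T_2}^\infty\ip s^{-3}ds\le\epsilon/4$. For large $N$, $u_N$ is close to $u$ on $[0,T_2]$. So $y^*(t)\le y_1$ implies $\int_{T_1}^t\|u_N\|_\infty^2\le3\epsilon/4$, and by continuity $y^*\le y_1$ for all times.

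Since $\|u_N\|_\infty$ is now integrable in time, $S_Ne$ is bounded in $H^4$. Duhamel's formula gives
\[
\|S_N(t)e\|_{W^{2,\infty}}\le C\ip t^{-3/2}+C\int_0^t\ip{t-s}^{-3/2}\ip s^{-3/2}ds\le C\ip t^{-3/2}.
\]
The same argument applies to $u$ and $S$. Finally, $\|S_N-S\|\le\int_\cI\|h_N-h\|\,dt\to0$ by dominated convergence.
\end{proof}

\end{document}
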